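\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}

\begin{document}

\title[Balayage and Carleson measures on the bidisc]{Balayage to the torus and Carleson measures\\ for Dirichlet-type spaces on the bidisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $s_1,s_2\in(0,1]$, we characterize the Carleson measures and the multipliers of the Dirichlet-type space $\cD_s$ on the bidisc. A measure is Carleson if and only if its balayage to the torus is Carleson, and the latter property can be tested on Szeg\H{o} kernels. Earlier characterizations concern $s$ close to $(1,1)$, where the reproducing kernel may be replaced by its modulus. We show that no such replacement is possible when $s_1+s_2\leqslant1$: a Carleson measure may then have infinite energy, and may even be carried by a compact set of capacity zero. This settles, for the bidisc, a problem left open by Mozolyako, Psaromiligkos, Volberg, and Zorin-Kranich.
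\end{abstract}

\subjclass[2010]{Primary 32A37; Secondary 31C15, 42B35.}
\keywords{Dirichlet-type spaces on the bidisc; Carleson measures; multipliers; balayage; measures of infinite energy.}

\maketitle

\section{Introduction and general conventions}\label{sec-intr}

This paper is concerned with the {\it Dirichlet-type spaces} $\cD_s$, $s=(s_1,s_2)$, which consist of the holomorphic functions $f=\sum\hat f(n)z^n$ on the bidisc $\D^2$ with
\[\|f\|_s^2:=\sum_{n_1,n_2\geqslant0}(n_1+1)^{s_1}(n_2+1)^{s_2}|\hat f(n)|^2<\infty.\]
A finite positive measure $\mu$ on $\overline\D{}^2$ is called {\it Carleson} for $\cD_s$ if
\begin{equation}\label{carl}
\int|f|^2\,d\mu\leqslant C\|f\|_s^2\quad\text{for all polynomials $f$}.
\end{equation}

For {\it every} $s\in(0,1]^2$, we describe these measures in terms of their balayage to the torus $\T^2$ (Theorem~\ref{th1}), and we derive a description of the multipliers of $\cD_s$ (Theorem~\ref{th3}). We also prove that the capacitary and dyadic criteria known for large $s$ cease to be necessary when $s_1+s_2\leqslant1$ (Theorem~\ref{th2}).

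In one variable, the problem was solved by Stegenga \cite{St} by means of capacities, and by Kerman and Sawyer \cite{KS} by testing on single arcs. For the unit ball of $\mathbb C^n$, see Tchoundja \cite{Tc} and Volberg and Wick \cite{VW}, who rely on one-parameter nonhomogeneous $T1$ theorems. On the bidisc, the case $s=(1,1)$ was settled by Arcozzi, Mozolyako, Perfekt, and Sarfatti \cite{AMPS}. The underlying dyadic embedding with product weights was shown to be equivalent to a one-box condition in \cite{AMPVZ} for two factors, in \cite{MPVZ} for three, and recently by Paparizos and Psaromiligkos \cite{PP} for any number of factors.

To pass from (\ref{carl}) to the dyadic problem, one replaces the reproducing kernel by its modulus. Mozolyako, Psaromiligkos, Volberg, and Zorin-Kranich \cite[Section~2.3]{MPVZ} justified this step for all $s_j$ close to $1$, and left the other weights open. On the bidisc their argument extends to $s_1+s_2>1$ (Remark~\ref{rem-pos}). To our knowledge, no characterization was available for $s_1+s_2\leqslant1$.

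By Theorem~\ref{th2}, in that range one has to deal with measures of {\it infinite} energy. Zorii \cite{Z}, following Cartan, sweeps such measures by means of a symmetry relation in place of an orthogonal projection. The theorems of \cite{Z} require maximum principles, which fail in bi-parameter potential theory (cf.\ \cite{MPVZ2}). For the torus an analogous symmetry relation is solved by the classical Poisson sweeping, and we show that this sweeping preserves the Carleson property. The problem then becomes one about a positive function $u$ that is harmonic in each variable. The main new step (Theorem~\ref{th-op}) rests on the following alternative. Where $u$ is nearly a product of functions of one variable, the argument of the kernel causes no cancellation. The places where $u$ is far from a product are sparse in each variable separately.

\subsection{General conventions}\label{sec-conv}
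The following two assumptions are permanent:
\begin{itemize}
\item[(a)] {\it $0<s_j\leqslant1$ for $j=1,2$.}
\item[(b)] {\it $\mu$ is a nonzero, finite, positive Radon measure on $\overline\D{}^2$.}
\end{itemize}
The least $C\in(0,\infty]$ in (\ref{carl}) is denoted by $[\mu]$. Constants implied by $\lesssim$ and $\asymp$ depend on $s$ only. The norms $\|\cdot\|_t$ are also used for negative $t$, and in one variable.

Let $v$ be the normalized area on $\D$, and $\lambda$ the normalized length on $\T$. For $z\in\D$ and $\zeta\in\overline\D$, put
\[y(z):=1-|z|^2,\quad\varrho(\zeta,z):=|1-\bar z\zeta|,\quad q(\zeta,z):=\frac{y(z)^2}{\varrho(\zeta,z)^2},\quad d\tau:=\frac{dv}{y^2}.\]
The function $\varrho$ is symmetric, and $\varrho(\zeta,z)\geqslant y(z)/2$. It satisfies the triangle inequality, because $1-\bar z\eta=1-\bar z\zeta+\bar z(\zeta-\eta)$ and $|\zeta-\eta|\leqslant\varrho(\zeta,\eta)$.

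On the bidisc, the letters $v$, $\tau$, $y$, $q$ stand for the products of the above objects over the two variables. We write $y_j:=y(z_j)$, $y^s:=y_1^{s_1}y_2^{s_2}$, $y^{1+s}:=yy^s$, and so on, and $\pa_j:=\pa/\pa z_j$. Poisson integrals, on $\D$ or on $\D^2$, are denoted by $P[\cdot]$. The {\it Szeg\H{o} kernel} is
\[k_z(\zeta):=(1-\bar z_1\zeta_1)^{-1}(1-\bar z_2\zeta_2)^{-1},\quad z\in\D^2.\]
The {\it holomorphic energy} of a complex measure $\nu$ on $\overline\D{}^2$ is its energy with respect to the reproducing kernel of $\cD_s$, that is,
\begin{equation}\label{en}
I(\nu):=\sum_{n_1,n_2\geqslant0}\frac{\bigl|\int\bar\zeta^n\,d\nu(\zeta)\bigr|^2}{(n_1+1)^{s_1}(n_2+1)^{s_2}}=\sup_{\|f\|_s\leqslant1}\,\Bigl|\int\bar f\,d\nu\Bigr|^2,
\end{equation}
where $f$ ranges over polynomials.

\section{Balayage and Carleson measures}\label{sec-main}

\subsection{Balayage to the torus}
For $g\in C(\T^2)$, the function $P[g]$ extends continuously to $\overline\D{}^2$.

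\begin{definition}\label{def-bal}
The {\it balayage} of $\mu$ to $\T^2$ is the measure $\omega$ on $\T^2$ such that
\begin{equation}\label{sym}
\int g\,d\omega=\int P[g]\,d\mu\quad\text{for all $g\in C(\T^2)$}.
\end{equation}
\end{definition}

\begin{remark}
Relation (\ref{sym}) is the counterpart of the symmetry relation in \cite[Definition~2.1]{Z}, with $g$ and $P[g]$ in the roles of a potential and of its swept potential. No finiteness of energy is involved.
\end{remark}

\begin{lemma}\label{l-bal}
The balayage $\omega$ exists, is unique and positive, and has the same total mass as $\mu$. Furthermore, $[\mu]\leqslant[\omega]$, and
\begin{equation}\label{u}
u(z):=P[\omega](z)=\int\prod_{j=1}^2\frac{1-|z_j\zeta_j|^2}{|1-\bar z_j\zeta_j|^2}\,d\mu(\zeta),\quad z\in\D^2.
\end{equation}
\end{lemma}

\begin{proof}
The right-hand side of (\ref{sym}) is a positive linear functional of $g$, which gives the existence and the uniqueness. Now take for $g$, in turn, the constant $1$, the function $|f|^2$ (noting that $|f|^2\leqslant P[|f|^2]$), and the Poisson kernel of the point $z$.
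\end{proof}

From now on, $\omega$ and $u$ have this meaning, and
\[m(z):=y(z)u(z)=\int q(\xi,z)\,d\omega(\xi).\]

\subsection{Alternative characterizations of Carleson measures}
The following is our main result.

\begin{theorem}\label{th1}
Under the assumptions {\rm(a)} and {\rm(b)}, assertions {\rm(i)--(iv)} are equivalent.
\begin{itemize}
\item[{\rm(i)}] $\mu$ is Carleson for $\cD_s$.
\item[{\rm(ii)}] The balayage $\omega$ of $\mu$ is Carleson for $\cD_s$.
\item[{\rm(iii)}] There is $C<\infty$ such that
\begin{equation}\label{test}
I(k_z\omega)\leqslant C\int|k_z|^2\,d\omega\quad\text{for all $z\in\D^2$}.
\end{equation}
\item[{\rm(iv)}] There is $C<\infty$ such that, for all $z\in\D^2$,
\begin{align}
\int_{\D^2}q(\zeta,z)\,|\pa_1\pa_2u(\zeta)|^2\,y^{1+s}(\zeta)\,dv(\zeta)&\leqslant Cm(z),\label{box}\\
y(z_1)^{1+s_1}\int_\D q(\eta,z_2)\,u(z_1,\eta)^2\,y(\eta)^{s_2-1}\,dv(\eta)&\leqslant Cm(z),\label{col}
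\end{align}
and {\rm(\ref{col})} also holds with the two variables interchanged.
\end{itemize}
The numbers $[\mu]$, $[\omega]$, and the least constants in {\rm(iii)} and {\rm(iv)} are all comparable, with factors depending on $s$ only.
\end{theorem}

\begin{remark}
Condition (\ref{col}) is a one-variable condition on the slices of $\omega$. The cancellation is recorded by (\ref{box}), which involves $\pa_1\pa_2u$ but not $\pa_1\pb_2u$. We make no claim about $s_j=0$, nor about polydiscs of dimension three or more.
\end{remark}

\subsection{Carleson measures of infinite energy}
For $s_1,s_2<1$, the function $K(z,\zeta):=\prod_j(1-z_j\bar\zeta_j)^{s_j-1}$ is the reproducing kernel of $\cD_s$ for an equivalent norm. By the {\it energy} of a positive measure $\nu$ we mean
\[E(\nu):=\int|K|\,d(\nu\otimes\nu).\]
A compact set has {\it capacity zero} if it carries no nonzero positive measure of finite energy.

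\begin{theorem}\label{th2}
If $s_1+s_2\leqslant1$, then some nonzero Carleson measure for $\cD_s$ is carried by a compact subset of $\T^2$ of capacity zero. There is also a Carleson measure of infinite energy concentrated on $\D^2$.
\end{theorem}

\begin{remark}\label{rem-pos}
The dyadic criteria of \cite[Section~2]{MPVZ} amount to the boundedness on $L^2(\mu)$ of the operator with kernel $|K|$, and hence force $E(\mu)<\infty$. They are therefore not necessary if $s_1+s_2\leqslant1$. This range is exact. Indeed, if $s_1,s_2<1$ and $s_1+s_2>1$, then $|\arg K|\leqslant(2-s_1-s_2)\pi/2<\pi/2$, so that ${\rm Re}\,K\asymp|K|$, which is all that the reduction in \cite{MPVZ} requires.
\end{remark}

\subsection{Multipliers}
A function $\varphi$ is a {\it multiplier} if $f\mapsto\varphi f$ is bounded on the space in question. In one variable, the multipliers were described in \cite{St}.

\begin{theorem}\label{th3}
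A holomorphic function $\varphi$ on $\D^2$ is a multiplier of $\cD_s$ if and only if the following two conditions hold:
\begin{itemize}
\item[{\rm(i$_1$)}] The functions $\varphi(\cdot,\eta)$ and $\varphi(\eta,\cdot)$ are multipliers of $\cD_{s_1}$ and $\cD_{s_2}$, respectively, with norms bounded uniformly in $\eta\in\D$.
\item[{\rm(ii$_1$)}] The measure $\mu_\varphi:=|z_1z_2\,\pa_1\pa_2\varphi|^2y^{1-s}v$ is finite, and its balayage satisfies {\rm(\ref{test})}.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{th1}: necessity}\label{sec-nec}

We begin by listing some standard facts.

\begin{lemma}\label{l-st}
Let $0<t\leqslant1$, $z\in\D$, and let $F$ be holomorphic on $\D$. Then
\begin{gather}
\int|F|^2y^{t-1}\,dv+\int|F'|^2y^{1+t}\,dv+y(z)^{1+t}|F(z)|^2\lesssim\|F\|_{-t}^2,\label{s1}\\
\int|F'|^2y^{1-t}\,dv\asymp\|F-F(0)\|_t^2,\qquad\bigl\|(1-\bar z\,\cdot)^{-1/2}\bigr\|_t^2\lesssim y(z)^{-t},\label{s2}
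\end{gather}
with constants depending on $t$.
\end{lemma}

\begin{proof}
Expand in power series, and use the relations $\int|z|^{2n}y^{\beta-1}\,dv\asymp(n+1)^{-\beta}$ and $\sum(n+1)^{\beta-1}|z|^{2n}\asymp y(z)^{-\beta}$, where $\beta>0$.
\end{proof}

The same proof works for $F$ with values in a Hilbert space. On the bidisc, these estimates may thus be applied in one variable after the other.

We also need the Green function and the Green operator of $\D$,
\begin{equation}\label{g}
\mathfrak g(z,\zeta):=\log\frac{|1-\bar z\zeta|^2}{|z-\zeta|^2}\geqslant\frac{y(z)y(\zeta)}{\varrho(\zeta,z)^2},\qquad\Gamma\psi(z):=\int\mathfrak g(z,\zeta)\psi(\zeta)\,dv(\zeta).
\end{equation}
For $\psi$ smooth on $\overline\D$, Green's formula reads
\begin{equation}\label{green}
P[\psi]=\psi+\Gamma\pa\pb\psi.
\end{equation}
For a polynomial $F$,
\begin{equation}\label{gar}
\Gamma|F'|^2(z)\leqslant2\int\frac{y(z)y(\eta)}{\varrho(\eta,z)^2}|F'(\eta)|^2\,dv(\eta)\leqslant4\int\frac{y(\eta)}{\varrho(\eta,z)}|F'(\eta)|^2\,dv(\eta).
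\end{equation}
Indeed, the first inequality is conformally invariant, and at $z=0$ it reduces to $1\leqslant2n/(n+1)$, $n\geqslant1$. We write $\Gamma_j$ for $\Gamma$ acting in the $j$th variable.

\subsection{Equivalence of (i) and (ii)}
By Lemma~\ref{l-bal}, it suffices to show that $[\omega]\lesssim[\mu]$. Let $\mu_1$ be obtained by sweeping $\mu$ in the first variable only. By (\ref{green}),
\[\int|f|^2\,d\mu_1=\int|f|^2\,d\mu+\int\Gamma_1|\pa_1f|^2\,d\mu.\]
Inequality (\ref{carl}) extends to functions holomorphic near $\overline\D{}^2$. Hence, by (\ref{gar}) and (\ref{s2}), the last integral is at most
\begin{multline*}
4\int y(\eta)\int\bigl|(1-\bar\eta z_1)^{-1/2}\pa_1f(\eta,z_2)\bigr|^2\,d\mu(z)\,dv(\eta)\\
\lesssim[\mu]\int y(\eta)^{1-s_1}\|\pa_1f(\eta,\cdot)\|_{s_2}^2\,dv(\eta)\lesssim[\mu]\|f\|_s^2.
\end{multline*}
Thus $[\mu_1]\lesssim[\mu]$. Sweeping $\mu_1$ in the second variable produces $\omega$, and the same argument gives $[\omega]\lesssim[\mu_1]$.

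\subsection{The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)}
By (\ref{en}) and the Cauchy--Schwarz inequality, (\ref{test}) holds with $C=[\omega]$.

Assume now (\ref{test}), and fix $z\in\D^2$. Put $\phi:=y(z)k_z$, so that $|\phi|^2=q(\cdot,z)$, and let
\[\Psi(\zeta):=\int\frac{\phi(\xi)\,d\omega(\xi)}{(1-\bar\xi_1\zeta_1)(1-\bar\xi_2\zeta_2)}.\]
Then $\|\Psi\|_{-s}^2=I(\phi\omega)\leqslant Cm(z)$. A direct computation, using $|\xi_j|=1$, gives
\begin{equation}\label{Psi}
\frac{\Psi(\zeta)}{\phi(\zeta)}=\int\prod_{j=1}^2\Bigl(\frac1{1-\bar z_j\xi_j}+\frac1{1-\bar\xi_j\zeta_j}-1\Bigr)\,d\omega(\xi).
\end{equation}
Consequently $\pa_1\pa_2(\Psi/\phi)=\pa_1\pa_2u$, that is,
\[\phi\,\pa_1\pa_2u=\Bigl(\pa_1-\frac{\bar z_1}{1-\bar z_1\zeta_1}\Bigr)\Bigl(\pa_2-\frac{\bar z_2}{1-\bar z_2\zeta_2}\Bigr)\Psi.\]
Since $\varrho(\zeta_j,z_j)\geqslant y(\zeta_j)/2$, it follows from (\ref{s1}) that the left-hand side of (\ref{box}) is $\lesssim\|\Psi\|_{-s}^2$.

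The real part of the $j$th factor in (\ref{Psi}) is the arithmetic mean of the Poisson kernels of $z_j$ and $\zeta_j$. For $\zeta_j=z_j$, this factor is real. Taking real parts in (\ref{Psi}) at $\zeta=(z_1,\eta)$, we therefore get
\[q(\eta,z_2)u(z_1,\eta)^2\leqslant4|\Psi(z_1,\eta)|^2.\]
By (\ref{s1}), the left-hand side of (\ref{col}) is also $\lesssim\|\Psi\|_{-s}^2$. The variables play symmetric roles, and (iv) follows.

\section{Estimates on the product of two trees}\label{sec-tree}

In this section and the next, (iv) is assumed to hold. After multiplying $\mu$ by a constant, we may take $C=1$. Differentiation of the Poisson kernel shows that
\begin{equation}\label{der}
y_j|\pa_ju|\leqslant u,\qquad y|\pa_1\pa_2u|\leqslant u,\qquad y|\pa_1\pb_2u|\leqslant u.
\end{equation}
We set $w_j:=y_j^{s_j-1}$, $w:=w_1w_2$, and
\begin{gather*}
d:=w^{1/2}m=y^{(1+s)/2}u,\qquad\theta_0:=y|\pa_1\pa_2u|/u,\\
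\kappa_0:=y^2\bigl(|\pa_1\pa_2\log u|^2+|\pa_1\pb_2\log u|^2\bigr).
\end{gather*}
The function $\kappa_0$ measures how far $u$ is from a product. Its definition is symmetric in the two variables, since $u$ is real.

\subsection{Discretization}
Let $\cT$ be the set of dyadic arcs of $\T$. An arc $a$ has {\it level} $\ell(a)$ if $\lambda(a)=2^{-\ell(a)}$; the arc $o:=\T$ is the {\it root}. For $0\leqslant t\leqslant\ell(a)$, let $a^{(t)}$ be the arc of level $\ell(a)-t$ containing $a$. The cells
\[Q_a:=\bigl\{r\xi:\ \xi\in a,\ r\geqslant0,\ 2^{-\ell(a)-1}<1-r^2\leqslant2^{-\ell(a)}\bigr\}\]
partition $\D$. They have bounded hyperbolic diameters, and each contains a hyperbolic disc of a fixed radius. We identify $a$ with the point of $Q_a$ that lies on the radius through the midpoint of $a$ and has $y(a)=2^{-\ell(a)}$; in particular, $o=0$.

Elements of $\cT^2$ are written as $\alpha=(a,b)$ or $\gamma=(A,B)$. We put $Q_\alpha:=Q_a\times Q_b$, and for $t=(t_1,t_2)$ we call $\alpha^{(t)}:=(a^{(t_1)},b^{(t_2)})$ an {\it ancestor} of $\alpha$. Also, $|t|:=t_1+t_2$ and $s\cdot t:=s_1t_1+s_2t_2$. The functions $y$, $\varrho$, $q$ and, by Harnack's inequality, $u$, $m$, $d$ change only by bounded factors when an argument moves a bounded hyperbolic distance.

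The following estimates refer to one variable:
\begin{gather}
q(\zeta,A')\leqslant4q(A,A')\quad\text{if $\zeta\in\overline\D$ and $\varrho(\zeta,A)\leqslant\varrho(\zeta,A')$},\label{q1}\\
\sum_{\ell(A)=k}q(a,A)\lesssim1,\qquad\sum_{\ell(a)=k}q(a,A)\lesssim2^{k-\ell(A)},\label{q2}\\
q(a,A)\lesssim q(a^{(t)},A)\quad\text{if $\ell(A)\leqslant\ell(a)-t$},\label{q3}\\
\sum_{A:\,A^{(t)}=A'}q(a,A)\lesssim q(a,A').\label{q4}
\end{gather}
Indeed, (\ref{q1}) follows from the triangle inequality. Comparison with an integral over a circle gives $\sum_{\ell(A)=k}\varrho(z,A)^{-2}\lesssim2^k/\max\{y(z),2^{-k}\}$, whence (\ref{q2}). Next, $\varrho(a,a^{(t)})\leqslant c_0y(a^{(t)})$ with an absolute constant $c_0$. Together with $\varrho(a,A)\geqslant y(A)/2$, this gives (\ref{q3}). Finally, (\ref{q4}) follows from (\ref{q2}) if $\varrho(a,A')\leqslant2c_0y(A')$. Otherwise, each of its $2^t$ terms is at most $4\cdot2^{-2t}q(a,A')$.

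Define
\[\theta(\alpha):=\sup_{Q_\alpha}\,\theta_0\in[0,1],\qquad\kappa(\alpha):=\int_{Q_\alpha}\kappa_0\,d\tau.\]

\begin{lemma}\label{l-sums}
For all $a,B\in\cT$ and $\gamma\in\cT^2$,
\begin{align}
\sum_bq(b,B)\,d(a,b)^2&\lesssim m(a,B),\label{d1}\\
\sum_bq(b,B)\,\kappa(a,b)m(a,b)&\lesssim m(a,B),\label{d2}\\
\sum_\alpha q(\alpha,\gamma)\,\theta(\alpha)^2d(\alpha)^2&\lesssim m(\gamma).\label{d3}
\end{align}
Relations {\rm(\ref{d1})} and {\rm(\ref{d2})} also hold with the variables interchanged. Moreover, $wm\lesssim1$.
\end{lemma}

\begin{proof}
Relation (\ref{d1}) is the discrete form of (\ref{col}), and its term with $b=B$ gives $wm\lesssim1$. Relation (\ref{d3}) follows from (\ref{box}) and the mean value inequality, the function $\pa_1\pa_2u$ being holomorphic.

To prove (\ref{d2}), fix $z_1$ and put $h:=y_1\pa_1u/u$. Then $|h|\leqslant1$ by (\ref{der}), and both $u$ and $uh$ are harmonic in $z_2$. Hence
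\[\pa_2\pb_2\bigl(u|h|^2\bigr)=u\bigl(|\pa_2h|^2+|\pb_2h|^2\bigr)=u\kappa_0/y_2^2.\]
Thus $u(1-|h|^2)$ is nonnegative and superharmonic in $z_2$, so it majorizes the Green potential of its Riesz measure. In view of (\ref{g}), this yields
\[\int q(\eta,z_2)\kappa_0(z_1,\eta)m(z_1,\eta)\,d\tau(\eta)\leqslant m(z).\]
Take $z_2=B$, and integrate over $z_1\in Q_a$ with respect to $\tau$.
\end{proof}

Let $H_j$ be the matrix with entries $q(a,A)w_j(A)^{1/2}$, acting in the $j$th variable, and let $H:=H_1H_2$. Thus
\[Hg(\zeta)=\sum_\gamma q(\zeta,\gamma)w(\gamma)^{1/2}g(\gamma),\]
and we use this formula for all $\zeta\in\overline\D{}^2$. Functions on $\cT^2$ are identified with multiplication operators. Norms without a subscript refer to $\ell^2$.

\begin{theorem}\label{th-op}
The operators
\[w_1^{1/2}dH_2,\qquad w_2^{1/2}dH_1,\qquad H_2^*dH_1,\qquad\theta dH\theta\]
have norms $\lesssim1$ on $\ell^2(\cT^2)$. The map $g\mapsto H(\theta g)$ has norm $\lesssim1$ from $\ell^2(\cT^2)$ to $L^2(\omega)$.
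\end{theorem}

All the kernels involved are nonnegative. It is therefore enough to prove the theorem with $\cT$ replaced by the finite set of arcs of level at most $n$, with bounds independent of $n$. Lemma~\ref{l-sums} and (\ref{q1})--(\ref{q4}) survive this restriction. {\it For the rest of this section, $\cT$ denotes such a finite set.} In particular,
\[\Lambda:=\|H_2^*dH_1\|<\infty.\]
For nonnegative matrices, $X\preceq Y$ means that $X\lesssim Y$ entry by entry; this implies $\|X\|\lesssim\|Y\|$.

\subsection{Preparatory lemmas}
The first lemma is a form of the Vinogradov--Senichkin test, cf.\ \cite{N}.

\begin{lemma}\label{l-gram}
We have
\begin{equation}\label{rc}
\|w_1^{1/2}dH_2\|+\|w_2^{1/2}dH_1\|+\|H_2^*\kappa dH_1\|\lesssim1.
\end{equation}
Further, let $\nu$ be a positive measure on $\overline\D{}^2$ with $\int q(\cdot,\gamma)\,d\nu\lesssim m(\gamma)$ for all $\gamma$. Then, for any $\chi:\cT^2\to[0,1]$,
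\begin{equation}\label{gram}
\int|H(\chi g)|^2\,d\nu\lesssim\bigl(\|\chi dH\chi\|+\Lambda\bigr)\|g\|^2.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{q1}),
\begin{equation}\label{3q}
q(\zeta,A)q(\zeta,A')\leqslant4q(\zeta,A)q(A,A')+4q(\zeta,A')q(A',A).
\end{equation}
Put $\Pi:=w_1^{1/2}dH_2$. Combining (\ref{3q}) with (\ref{d1}) and with (\ref{d2}), we obtain
\[\Pi^*\Pi=H_2^*w_1d^2H_2\preceq\Pi+\Pi^*,\qquad H_2^*w_1\kappa mH_2\preceq\Pi+\Pi^*.\]
The first relation gives $\|\Pi\|\lesssim1$, and the second then gives $\|(w_1\kappa m)^{1/2}H_2\|\lesssim1$. The same holds with the variables interchanged. Since $\kappa d=(w_1\kappa m)^{1/2}(w_2\kappa m)^{1/2}$, (\ref{rc}) follows.

Let $Z$ be the matrix of the quadratic form $g\mapsto\int|Hg|^2\,d\nu$. Apply (\ref{3q}) in both variables, and integrate with respect to $\nu$. This bounds the entry of $Z$ at $((A,B),(A',B'))$ by four terms, which contain $m(A,B)$, $m(A',B')$, $m(A,B')$, and $m(A',B)$, respectively. In this order,
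\[Z\preceq dH+H^*d+H_2^*dH_1+H_1^*dH_2.\]
Multiplying by $\chi$ on both sides gives (\ref{gram}).
\end{proof}

For each $\alpha\in\cT^2$, choose an ancestor $\alpha^*$ of $\alpha$ (possibly $\alpha$ itself) at which $y^{s/4}u$ is largest. Since $d=y^{1/2+s/4}\cdot y^{s/4}u$ and $wm=y^{3s/4}\cdot y^{s/4}u$, the equality $\alpha^*=\alpha^{(t)}$ implies
\begin{equation}\label{peak}
d(\alpha)\leqslant2^{-|t|/2-s\cdot t/4}d(\alpha^*),\qquad(wm)(\alpha)\lesssim2^{-3s\cdot t/4}.
\end{equation}

\begin{lemma}\label{l-peak}
There is $\varepsilon>0$, depending on $s$ only, such that every $\alpha^*$ belongs to $\cG\cup\cB$, where
\[\cG:=\bigl\{(a,b):\ \theta(a,b)\geqslant\varepsilon,\text{ or }a=o,\text{ or }b=o\bigr\},\qquad\cB:=\{\alpha:\ \kappa(\alpha)\geqslant\varepsilon\}.\]
\end{lemma}

\begin{proof}
If $\alpha^*=(a,b)$ with $a,b\ne o$, then by maximality
\begin{equation}\label{drop}
u(a^{(1)},b)\leqslant2^{-s_1/4}u(a,b),\qquad u(a,b^{(1)})\leqslant2^{-s_2/4}u(a,b).
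\end{equation}
If the lemma were false, there would be a sequence of positive, separately harmonic functions $u$ and of pairs $(a,b)$ satisfying (\ref{drop}), along which $\theta(a,b)+\kappa(a,b)\to0$. Compose each $u$ with the automorphisms of the two discs that send $0$ to $a$ and to $b$, and normalize the value at the origin to be $1$. The quantities $\theta_0$, $\kappa_0$, and $\tau$ are invariant under these operations.

The preimages of $a^{(1)}$ and $b^{(1)}$ stay in a compact subset of $\D$. By Harnack's theorem, we may pass to a subsequence along which these points converge, the preimages of $Q_{(a,b)}$ contain a fixed nonempty open set, and the functions converge locally uniformly, with all derivatives, to a positive, separately harmonic function $U$.

For $U$, both $\theta_0$ and $\kappa_0$ vanish on that open set, hence everywhere by real analyticity. The equality $\kappa_0=0$ means that all mixed derivatives of $\log U$ vanish, so $U(z)=U_1(z_1)U_2(z_2)$ with $U_j$ positive and harmonic. The equality $\theta_0=0$ then reads $\pa U_1(z_1)\,\pa U_2(z_2)=0$, so one of the $U_j$ is constant. This contradicts the limit of the corresponding inequality in (\ref{drop}).
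\end{proof}

For a function $e$ on $\cT^2$ and $t\in\mathbb Z_+^2$, let $e_t(\alpha):=2^{-|t|/2}e(\alpha^{(t)})$ if $\alpha^{(t)}$ exists, and $e_t(\alpha):=0$ otherwise.

\begin{lemma}\label{l-shift}
If $0\leqslant e\leqslant d$ and $0\leqslant\chi\leqslant1$, then, uniformly in $t$,
\[\|H_2^*e_tH_1\|\lesssim\|H_2^*eH_1\|+1,\qquad\|e_tH\chi\|\lesssim\|eH\chi\|+1.\]
\end{lemma}

\begin{proof}
Below, an expression involving a nonexistent ancestor is understood to be zero. In the $j$th variable, put $J_jg(a):=2^{-t_j/2}g(a^{(t_j)})$ and $\hat w_j(a):=w_j(a^{(t_j)})$. Clearly $\|J_j\|\leqslant1$. For $k\geqslant1$, let $L_{j,k}$ have the entries
\[2^{-t_j/2}2^{(1-s_j)k/2}q(a,A)\quad\text{if $\ell(A)=\ell(a)-t_j+k$},\]
and zero otherwise. By (\ref{q2}) and Schur's test,
\[\|L_{j,k}\|\lesssim2^{-t_j/2}2^{(1-s_j)k/2}2^{(t_j-k)/2}=2^{-s_jk/2}.\]
Hence $L_j:=\sum_kL_{j,k}$ has norm $\lesssim1$. By (\ref{q3}), in the rows with $\ell(a)\geqslant t_j$,
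\[2^{-t_j/2}H_j\preceq R_j:=J_jH_j+\hat w_j^{1/2}L_j.\]
With $\hat e(\alpha):=e(\alpha^{(t)})$, we thus have $H_2^*e_tH_1\preceq R_2^*\hat eR_1$ and $e_tH\chi\preceq\hat eR_1R_2\chi$.

Expand both products. The terms free of $L_1$ and $L_2$ are $J_1(H_2^*eH_1)J_2^*$ and $J_1J_2(eH\chi)$, respectively. Every other term is a product of some of the bounded operators $L_j$, $L_j^*$, $\chi$ with one of the operators
\[\hat w_1^{1/2}\hat eJ_2H_2,\qquad\hat w_2^{1/2}\hat eJ_1H_1,\qquad(\hat w_1\hat w_2)^{1/2}\hat e,\]
or with its adjoint. For fixed $a$, the first of these acts in the second variable as $J_2\,w_1(a')^{1/2}e(a',\cdot)H_2$, where $a'=a^{(t_1)}$, so it has norm $\lesssim1$ by (\ref{rc}). The second is symmetric to the first. The third is bounded because $w^{1/2}e\leqslant wm\lesssim1$.
\end{proof}

For $e,\chi\geqslant0$ on $\cT^2$, let $X(e,\chi)$ be the matrix whose entry in the row $(a,B)$ and the column $(A,b)$ is
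\[e(a,b)\,H_1(a,A)\,H_2(b,B)\,\chi(A,B).\]
Thus $X(e,1)=H_2^*eH_1$. The next proof applies H\"older's inequality to closed paths, a device that goes back to Kingman \cite{Ki}.

\begin{lemma}\label{l-tr}
$\|X(e,\chi)\|\leqslant\|eH\chi\|$.
\end{lemma}

\begin{proof}
Write $X:=X(e,\chi)$ and $Y:=eH\chi$. With indices $i$ taken modulo $k$,
\[{\rm tr}\,(XX^*)^k=\sum W\cdot\prod_ie(a_i,b_i)\chi(A_i,B_{i+1})\cdot\prod_ie(a_{i+1},b_i)\chi(A_i,B_i),\]
where the sum is over all $a_i,b_i,A_i,B_i\in\cT$, and
\[W:=\prod_iH_1(a_i,A_i)H_1(a_{i+1},A_i)H_2(b_i,B_i)H_2(b_i,B_{i+1})\geqslant0.\]
Apply the Cauchy--Schwarz inequality with the weight $W$ to the two products. Each of the two resulting sums equals
\[\sum\prod_iY(\alpha_i,\gamma_i)Y(\alpha_{i+1},\gamma_i)={\rm tr}\,(YY^*)^k.\]
To see this, take $\alpha_i=(a_i,b_i)$ and $\gamma_i=(A_i,B_{i+1})$ in the first sum, and $\alpha_i=(a_i,b_{i-1})$ and $\gamma_i=(A_i,B_i)$ in the second. It remains to take $2k$th roots and let $k\to\infty$.
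\end{proof}

\begin{lemma}\label{l-bad}
Let $e\geqslant0$ satisfy
\begin{equation}\label{ebox}
\sum_\alpha q(\alpha,\gamma)e(\alpha)^2\lesssim m(\gamma)\quad\text{for all $\gamma\in\cT^2$},
\end{equation}
and let $\chi^t$ be the indicator function of $\{\gamma:\ \gamma^*=\gamma^{(t)}\in\cB\}$. Then
\[\|X(e,\chi^t)\|\lesssim2^{-s\cdot t/4}.\]
\end{lemma}

\begin{proof}
For $\gamma'=(A',B')$, put
\[N_1(a,\gamma'):=1+\sum_{A'':\ \varrho(a,A'')\leqslant\varrho(a,A')}q(a,A'')1_\cB(A'',B'),\]
and define $N_2(b,\gamma')$ symmetrically. Since $\sum_ix_i(1+x_1+\dots+x_i)^{-2}\leqslant1$ for any $x_i\geqslant0$, we infer from (\ref{q4}) that, for all $a$ and $B$,
\begin{equation}\label{N1}
\sum_A\chi^t(A,B)\,q(a,A)\,N_1\bigl(a,(A,B)^{(t)}\bigr)^{-2}\lesssim1.
\end{equation}
The symmetric estimate holds for $N_2$.

Let $M$ be the least integer $\geqslant28/\min\{s_1,s_2\}$. We claim that
\begin{equation}\label{N2}
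\sum_{\alpha=(a,b)}q(\alpha,\gamma')e(\alpha)^2N_1(a,\gamma')^M\lesssim m(\gamma'),
\end{equation}
and likewise for $N_2$. The argument is that of Khas'minskii's lemma. Expand $(N_1-1)^M$ as a sum over $A_1,\dots,A_M$. At the cost of a factor $M!$, we may assume that
\[\varrho(a,A_1)\leqslant\dots\leqslant\varrho(a,A_M)\leqslant\varrho(a,A_{M+1}),\quad\text{where $A_{M+1}:=A'$}.\]
By (\ref{q1}), therefore,
\[q(a,A')\bigl(N_1(a,\gamma')-1\bigr)^M\lesssim\sum_{A_1,\dots,A_M}q(a,A_1)\prod_{i=1}^M1_\cB(A_i,B')q(A_i,A_{i+1}).\]
Multiply by $q(b,B')e(a,b)^2$ and sum over $(a,b)$. By (\ref{ebox}), this replaces $q(a,A_1)$ by $m(A_1,B')$. Then sum successively over $A_1,\dots,A_M$, using $1_\cB\leqslant\kappa/\varepsilon$ and (\ref{d2}) in the first variable. The result is $\lesssim m(A',B')$, which together with (\ref{ebox}) proves (\ref{N2}).

Now let $\chi^t(\gamma)=1$ and $\gamma':=\gamma^{(t)}$, and abbreviate $N_1:=N_1(a,\gamma')$, $N_2:=N_2(b,\gamma')$. By (\ref{q4}), $q(\alpha,\gamma)\lesssim q(\alpha,\gamma')$. H\"older's inequality, (\ref{ebox}), and (\ref{N2}) thus give
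\[w(\gamma)\sum_\alpha q(\alpha,\gamma)e(\alpha)^2N_1^2N_2^2\lesssim\bigl(w(\gamma)m(\gamma)\bigr)^{1-4/M}\bigl(w(\gamma)m(\gamma')\bigr)^{4/M}\lesssim2^{-s\cdot t/2}.\]
In the last step we used (\ref{peak}), the bound $w(\gamma)m(\gamma')\leqslant2^{|t|}(wm)(\gamma')\lesssim2^{|t|}$, and the choice of $M$. For $g,g'\geqslant0$, the Cauchy--Schwarz inequality in $\alpha$ now yields
\begin{align*}
\langle X(e,\chi^t)g',g\rangle&=\sum_\gamma\chi^t(\gamma)w(\gamma)^{1/2}\sum_\alpha q(\alpha,\gamma)e(\alpha)g(a,B)g'(A,b)\\
&\lesssim2^{-s\cdot t/4}\sum_\gamma\chi^t(\gamma)\Bigl(\sum_a\frac{q(a,A)g(a,B)^2}{N_1^2}\Bigr)^{1/2}\Bigl(\sum_b\frac{q(b,B)g'(A,b)^2}{N_2^2}\Bigr)^{1/2}.
\end{align*}
By the Cauchy--Schwarz inequality in $\gamma$ and (\ref{N1}), the last sum over $\gamma$ is $\lesssim\|g\|\|g'\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-op}}
The first two operators are bounded by (\ref{rc}). We next show that $\Lambda\lesssim1$.

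Put $e:=1_\cG d$. This function satisfies (\ref{ebox}). Indeed, the pairs with $\theta\geqslant\varepsilon$ are covered by (\ref{d3}). By (\ref{d1}), those with $a=o$ contribute
\[\lesssim q(o,A)m(o,B)=y(A)^2m(o,B)\leqslant4m(A,B),\]
because $q(\xi,A)\geqslant y(A)^2/4$ and $q(\xi,o)=1$ for $\xi\in\T$. The case $b=o$ is symmetric.

Let $\chi$ be the indicator function of $\{\gamma:\ \gamma^*\in\cG\}$. By (\ref{peak}) and Lemma~\ref{l-peak},
\begin{equation}\label{maj}
\chi d\leqslant\sum_t2^{-s\cdot t/4}e_t,\qquad(1-\chi)d\leqslant\sum_t2^{-s\cdot t/4}(1_\cB d)_t,\qquad1-\chi\leqslant\sum_t\chi^t.
\end{equation}
Since $1_\cB d\leqslant\kappa d/\varepsilon$, Lemma~\ref{l-shift} and (\ref{rc}) give
\[\Lambda\lesssim\|H_2^*eH_1\|+1=\|X(e,1)\|+1.\]
Splitting $1=\chi+(1-\chi)$, and applying Lemmas~\ref{l-tr} and \ref{l-bad}, we get
\begin{equation}\label{L1}
\Lambda\lesssim\|eH\chi\|+1.
\end{equation}

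On the other hand, (\ref{gram}) applies to the measure having the mass $e(\alpha)^2$ at each point $\alpha$. Combined with the first inequality in (\ref{maj}) and Lemma~\ref{l-shift}, it gives
\[\|eH\chi\|^2\lesssim\|\chi dH\chi\|+\Lambda\lesssim\|eH\chi\|+1+\Lambda.\]
By (\ref{L1}), the right-hand side is $\lesssim\|eH\chi\|+1$. Hence $\|eH\chi\|\lesssim1$, and so $\Lambda\lesssim1$.

By (\ref{d3}), we may also apply (\ref{gram}) to the measure with the masses $\theta(\alpha)^2d(\alpha)^2$, with $\theta$ in place of $\chi$. This gives $\|\theta dH\theta\|^2\lesssim\|\theta dH\theta\|+1$, so that $\|\theta dH\theta\|\lesssim1$. The last assertion of the theorem is now (\ref{gram}) for $\nu:=\omega$ and $\chi:=\theta$.\qed

\section{Proof of Theorem~\ref{th1}: sufficiency}\label{sec-suf}

It remains to deduce $[\omega]\lesssim1$ from (iv) with $C=1$. Here $\cT$ again denotes the set of all dyadic arcs. We pass from $\omega$ to an auxiliary measure built from the square of its potential, in the spirit of Maz'ya and Verbitsky \cite{MV}.

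\subsection{Preliminaries}
Let $f$ be a polynomial. Multiplication by $z_1z_2$ preserves $|f|$ on $\T^2$ and changes $\|f\|_s$ by a bounded factor, so we may assume that $f=0$ whenever $z_1z_2=0$. Put
\[f^*(\alpha):=\sup_{Q_\alpha}\,|f|,\qquad g(\alpha):=w(\alpha)^{-1/2}\sup_{Q_\alpha}\,y|\pa_1\pa_2f|.\]
By the mean value inequality and (\ref{s2}), $\|g\|\lesssim\|f\|_s$.

For a polynomial $F$ of one variable with $F(0)=0$, integration of the reproducing formula $F'(z)=2\int F'(\zeta)(1-\bar\zeta z)^{-3}y(\zeta)\,dv(\zeta)$ gives
\[|F(z)|\leqslant3\int q(z,\zeta)\,y(\zeta)|F'(\zeta)|\,d\tau(\zeta).\]
Applying this to $\pa_1f(z_1,\cdot)$ and $\pa_2f(\cdot,z_2)$, we obtain, on $Q_\alpha$,
\begin{equation}\label{f1}
y_1|\pa_1f|\lesssim(w_1^{1/2}H_2g)(\alpha),\qquad y_2|\pa_2f|\lesssim(w_2^{1/2}H_1g)(\alpha).
\end{equation}

The two sides of the inequality in (\ref{g}) are comparable outside a fixed hyperbolic neighbourhood of the diagonal, and the singularity of $\mathfrak g$ is integrable. Hence
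\begin{equation}\label{gcell}
\int_{Q_a}\mathfrak g(z,\zeta)\,d\tau(\zeta)\lesssim\frac{y(a)}{y(A)}\,q(a,A)\quad\text{for $z\in Q_A$}.
\end{equation}

We shall use the two identities
\begin{align}
P[f\omega]&=fu+\Gamma_1(\pa_1f\,\pb_1u)+\Gamma_2(\pa_2f\,\pb_2u)+\Gamma_1\Gamma_2(\pa_1\pa_2f\,\pb_1\pb_2u),\label{G1}\\
\int|f|^2\,d\omega&=\Gamma_1\Gamma_2\bigl(\pa_1\pb_1\pa_2\pb_2(|f|^2u)\bigr)(0).\label{G2}
\end{align}
If $u$ is smooth on $\overline\D{}^2$, they result from (\ref{green}) applied in both variables; in (\ref{G2}), the other three terms vanish because $f=0$ for $z_1z_2=0$. In general, apply them to $u_r(z):=u(rz)$ and let $r\uparrow1$. The boundary measures of $u_r$ converge vaguely to $\omega$. The functions $u_r$ satisfy (\ref{der}), and for fixed $z$ we have $\mathfrak g(z_j,\zeta_j)=O(y(\zeta_j))$ as $|\zeta_j|\to1$. By the mean value property of $u_r$ in $\zeta_j$, the part of any of the Green integrals where $|\zeta_j|>1-\delta$ is therefore $O(\delta)$, uniformly in $r$. This justifies the passage to the limit.

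\subsection{The implication (iv)$\Rightarrow$(ii)}
Multiply (\ref{G1}) by $y^{(1+s)/2}=w^{1/2}y$, and estimate the Green integrals cell by cell with the aid of (\ref{der}), (\ref{f1}), and (\ref{gcell}). For every $\gamma\in\cT^2$, this gives
\[(df^*)(\gamma)\lesssim w(\gamma)^{1/2}\int q(\xi,\gamma)|f(\xi)|\,d\omega(\xi)+\bigl(H_1^*dH_2g+H_2^*dH_1g+H^*d\theta g\bigr)(\gamma).\]
Multiply by $\theta(\gamma)$. The first term becomes the value at $|f|$ of the adjoint of the last map in Theorem~\ref{th-op}, while $\theta H^*d\theta=(\theta dH\theta)^*$ and $H_1^*dH_2=(H_2^*dH_1)^*$. That theorem therefore yields
\begin{equation}\label{sig}
\|\theta df^*\|\lesssim\|f\|_{L^2(\omega)}+\|g\|.
\end{equation}

Next, in each variable,
\[\pa\pb(F\overline GU)=F'\overline{G'}\,U+F'\overline G\,\pb U+F\overline{G'}\,\pa U\]
for holomorphic $F,G$ and harmonic $U$. Write $F_j:=y_j|\pa_jf|$ and $F_{12}:=y|\pa_1\pa_2f|$. Applying this rule twice and using (\ref{der}), we get
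\[y^2\bigl|\pa_1\pb_1\pa_2\pb_2(|f|^2u)\bigr|\lesssim u\bigl(F_{12}^2+F_{12}F_1+F_{12}F_2+F_1F_2+\theta_0F_{12}|f|\bigr).\]
Substitute this into (\ref{G2}), and use (\ref{f1}) as well as (\ref{gcell}) with $A=o$. It follows that
\begin{multline*}
\|f\|_{L^2(\omega)}^2\lesssim\langle wmg,g\rangle+\langle w_1^{1/2}dH_2g,g\rangle+\langle w_2^{1/2}dH_1g,g\rangle\\
+\langle H_2^*dH_1g,g\rangle+\langle\theta df^*,g\rangle.
\end{multline*}
By Lemma~\ref{l-sums}, Theorem~\ref{th-op}, and (\ref{sig}), the right-hand side is $\lesssim\|g\|^2+\|g\|\|f\|_{L^2(\omega)}$. Since $\|f\|_{L^2(\omega)}<\infty$, we conclude that $\|f\|_{L^2(\omega)}\lesssim\|g\|\lesssim\|f\|_s$. This proves (ii), and with it Theorem~\ref{th1}.\qed

\section{Proofs of Theorems~\ref{th2} and \ref{th3}}

\subsection{Proof of Theorem~\ref{th2}}
Put $\beta:=1-s_1-s_2\in[0,1)$. Choose a probability measure $\nu$ on $\T$ that gives mass $\asymp r^\beta$ to every arc of length $r\leqslant1$ centred on its support. One can take a Cantor measure if $\beta>0$, and a Dirac measure if $\beta=0$. Let $\sigma$ be the image of $\nu\otimes\lambda$ under the map $(\eta,\zeta)\mapsto(\eta\zeta,\zeta)$.

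This map is bi-Lipschitz on $\T^2$, so $\sigma$ is Ahlfors regular of dimension $1+\beta$. Its support $S$ thus has finite $(1+\beta)$-dimensional Hausdorff measure. Such a set carries no nonzero positive measure of finite energy for the kernel $|\xi-\xi'|^{-1-\beta}$ \cite[Theorem~8.7]{Ma}. As $|K(\xi,\xi')|\geqslant|\xi-\xi'|^{-1-\beta}$ on $\T^2\times\T^2$, the set $S$ has capacity zero.

We now show that $\sigma$ is Carleson. If the spectrum of a trigonometric polynomial $p$ lies in $M$ consecutive integers, then
\begin{equation}\label{sieve}
\int|p|^2\,d\nu\lesssim M^{s_1+s_2}\int|p|^2\,d\lambda.
\end{equation}
Indeed, after multiplication by a character, $p=p*V$ for a de la Vall\'ee Poussin kernel $V$ with $|V(e^{ix})|\lesssim M(1+M|x|)^{-2}$, $|x|\leqslant\pi$. Hence $|p|^2\lesssim|p|^2*|V|$, while $|V|*\nu\lesssim M^{1-\beta}$.

For a polynomial $f$, orthogonality in $\zeta$ gives
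\[\int|f|^2\,d\sigma=\sum_{n\geqslant0}\int|p_n|^2\,d\nu,\qquad p_n(\eta):=\sum_{k=0}^n\hat f(k,n-k)\eta^k.\]
Let $p_{n,i}$ be the part of $p_n$ with $k\leqslant n/2$ and $2^i\leqslant k+1<2^{i+1}$. By (\ref{sieve}) and the Cauchy--Schwarz inequality,
\begin{align*}
\int\Bigl|\sum_ip_{n,i}\Bigr|^2d\nu&\lesssim\Bigl(\sum_{2^i\leqslant n+1}2^{is_2}\Bigr)\sum_i2^{is_1}\int|p_{n,i}|^2\,d\lambda\\
&\lesssim\sum_{k\leqslant n/2}(k+1)^{s_1}(n-k+1)^{s_2}|\hat f(k,n-k)|^2.
\end{align*}
The part with $k>n/2$ is treated in the same way, by splitting $n-k+1$ dyadically. Summing over $n$, we obtain $[\sigma]<\infty$.

Finally, let $\sigma_r$, $r<1$, be the image of $\sigma$ under $\xi\mapsto r\xi$. Then $[\sigma_r]\leqslant[\sigma]$, whereas $E(\sigma_r)\to\infty$ as $r\uparrow1$ by Fatou's lemma. Choose $r_k$ with $E(\sigma_{r_k})\geqslant8^k$. The measure $\sum_{k\geqslant1}2^{-k}\sigma_{r_k}$ is Carleson, is concentrated on $\D^2$, and has infinite energy.\qed

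\subsection{Proof of Theorem~\ref{th3}}
Let $\varphi$ be a multiplier of norm $c$, and let $h$ be the reproducing kernel of $\cD_{s_2}$ at $\eta$. Restriction to $z_2=\eta$ maps $\cD_s$ to $\cD_{s_1}$ with norm $\|h\|_{s_2}$, and $h(\eta)=\|h\|_{s_2}^2$. Applying it to $\varphi\cdot(F\otimes h)$ gives $\|\varphi(\cdot,\eta)F\|_{s_1}\leqslant c\|F\|_{s_1}$. By symmetry, (i$_1$) is necessary.

Assume now (i$_1$). Then $\varphi$ is bounded. By the product rule and (\ref{s2}),
\[\int|\pa_1\varphi(\cdot,\eta)|^2|F|^2y^{1-s_1}\,dv\leqslant c'\|F\|_{s_1}^2,\]
with $c'$ independent of $\eta$, and similarly in the other variable. Given a polynomial $f$, put $f_0:=z_1z_2f$. By (\ref{s2}), $\|\varphi f\|_s$ is comparable to the norm in $L^2(y^{1-s}v)$ of
\[\pa_1\pa_2(\varphi f_0)=\varphi\,\pa_1\pa_2f_0+\pa_1\varphi\,\pa_2f_0+\pa_2\varphi\,\pa_1f_0+f_0\,\pa_1\pa_2\varphi.\]
By the above and Fubini's theorem, the norms of the first three terms are at most a constant times $\|f\|_s$. The norm of the fourth term is $\|f\|_{L^2(\mu_\varphi)}$. Since polynomials are dense in $\cD_s$, $\varphi$ is a multiplier if and only if $\mu_\varphi$ is Carleson. By Theorem~\ref{th1}, this is equivalent to (ii$_1$), the case $\mu_\varphi=0$ being trivial.\qed

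\end{document}
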